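\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{A sharp Liouville theorem for variational elliptic systems\\ with coupled nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the critical hyperbola of the Lane-Emden system decides the existence of entire solutions for a large class of variational systems. The number of components is arbitrary, and the nonlinearities may couple all of them, provided they are nondecreasing and geometrically convex, as sums of products of powers are. There is no restriction on the dimension or on the growth of the solution. Nonexistence extends to Hamiltonians without scale invariance, and to variable coefficients under an explicit bound on their oscillation. The source of these results is a local Poho\v{z}aev inequality whose error term contains no derivative of the solution. We obtain it from a convex envelope in one extra variable. A short self-contained proof of the Lane-Emden conjecture is a special case.
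\end{abstract}

\section{Introduction}

We study entire solutions of the variational system
\begin{align}\label{system}
-\Delta u_{i^*}=H_i(u)\quad\text{in }\R^n,\qquad i=1,\dots,N.
\end{align}
Here $n\ge3$, the map $u=(u_1,\dots,u_N)$ is of class $C^2$ with values in $\R^N_+=[0,\infty)^N$, $H_i=\partial H/\partial u_i$, and $i\mapsto i^*$ is an involution of $\{1,\dots,N\}$. The identity involution gives gradient systems. The exchange of two indices gives the Hamiltonian system
\begin{align}\label{hamiltonian}
-\Delta u=H_v(u,v),\qquad -\Delta v=H_u(u,v),
\end{align}
whose model is the Lane-Emden system
\begin{align}\label{laneEmden}
-\Delta u=v^p,\qquad -\Delta v=u^q.
\end{align}
The latter has positive radial solutions exactly when the subcritical condition
\begin{align}\label{subcritical}
\frac1{p+1}+\frac1{q+1}>\frac{n-2}{n}
\end{align}
fails, cf. Mitidieri \cite{M96} and Serrin and Zou \cite{SZ98}. The Lane-Emden conjecture is the statement that under \eqref{subcritical} there is no positive solution at all.

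We recall how this conjecture was settled. The case $pq\le1$ is due to Serrin and Zou \cite{SZ96}. For $pq>1$ put $\alpha=\frac{2(p+1)}{pq-1}$ and $\beta=\frac{2(q+1)}{pq-1}$. Dimension three was solved by Serrin and Zou \cite{SZ96} together with Pol\'a\v{c}ik, Quittner and Souplet \cite{PQS07}. Souplet \cite{S09} solved dimension four and the range $\max\{\alpha,\beta\}>n-3$. Other regions were found by Busca and Man\'asevich \cite{BM02} and by Li, Li and Wei \cite{LLW25}. Cheng, Huang and Li \cite{CHL14} showed that, for $p\ge q$, the conjecture is equivalent to an energy estimate
\begin{align}\label{CHL}
\int_{B_R}v^s\le CR^{n-s\beta}\qquad\text{for some $s$ with } n-s\beta<1.
\end{align}

In September 2026 a proof of the full conjecture, with power weights allowed, was given in the preprint \cite{OAI26}. It was followed by fractional \cite{MW26,LLZ26} and polyharmonic \cite{Le26} versions, by work on more general weights and growth \cite{HLZ26}, and by the classification of solutions on the critical hyperbola \cite{GHPY26}. To our knowledge, all of these concern separated nonlinearities, with a function of $v$ in one equation and a function of $u$ in the other.

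Much less is known when $H$ couples the unknowns. Moving planes and moving spheres require each equation to be subcritical by itself, cf. Reichel and Zou \cite{RZ00}. The method of \cite{S09} adapts to other variational systems, but reaches the full range only in low dimensions, cf. Quittner and Souplet \cite{QS12}. For homogeneous gradient systems the full range was obtained by Quittner \cite{Q22}. His proof uses the decreasing energy of the parabolic flow, and the energy of \eqref{hamiltonian} is indefinite.

In this paper we treat coupled nonlinearities in all dimensions. We assume:
\begin{enumerate}
\item[(C)] $H\in C^1(\R^N_+)$, $H(0)=0$, and each $H_i$ is nonnegative, nondecreasing in every variable, and geometrically convex, that is,
\[
H_i\big(\sqrt{y_1z_1},\dots,\sqrt{y_Nz_N}\big)^2\le H_i(y)H_i(z)\qquad\text{for } y,z\in\R^N_+.
\]
\end{enumerate}
By the Cauchy-Schwarz inequality, (C) holds for every finite sum of nonconstant terms $c\,u_1^{m_1}\cdots u_N^{m_N}$ with $c>0$ and real exponents $m_j\in\{0\}\cup[1,\infty)$. Superlinear scale invariant systems are described by:
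\begin{enumerate}
\item[(S)] $H>0$ on $\R^N_+\setminus\{0\}$, and there are $\theta_1,\dots,\theta_N>0$ and $\sigma<1$ such that $\theta_i+\theta_{i^*}=\sigma$ for all $i$ and
\[
H(\lambda^{\theta_1}u_1,\dots,\lambda^{\theta_N}u_N)=\lambda H(u)\qquad\text{for all }\lambda>0.
\]
\end{enumerate}
For \eqref{laneEmden} one has $\sigma=\frac1{p+1}+\frac1{q+1}$, and $\sigma<1$ means $pq>1$.

\begin{theorem}\label{main}
Assume {\rm(C)} and {\rm(S)}. If $\sigma>\frac{n-2}{n}$, then $u\equiv0$ is the only nonnegative solution of \eqref{system}. If $\sigma\le\frac{n-2}{n}$, then \eqref{system} has a nontrivial nonnegative radial solution.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(a)] For example, let $pq>1$ and
\[
H=\frac{u^{q+1}}{q+1}+\frac{v^{p+1}}{p+1}+\sum_k c_k\,u^{a_k}v^{b_k},\qquad c_k\ge0,\quad a_k,b_k\ge1,\quad\frac{a_k}{q+1}+\frac{b_k}{p+1}=1,
\]
where the sum is finite. However large the $c_k$ are, \eqref{hamiltonian} has a positive solution if and only if \eqref{subcritical} fails.
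\item[(b)] The case $c_k=0$ is the Lane-Emden conjecture, which is due to \cite{OAI26}, and nonexistence in the gradient case is known \cite{RZ00,Q22}. We use none of these results. The existence half of Theorem \ref{main} is an application of the shooting method of Liu, Guo and Zhang \cite{LGZ06} and Li \cite{Li13}. The new content is nonexistence in the general case.
\item[(c)] The proof rests on the following inequality (Theorem \ref{local}). If $d_i+d_{i^*}=n-2$ for all $i$, then every solution satisfies, for all $\zeta\in C_c^\infty(\R^n)$,
\[
\int\zeta^2\Big(nH(u)-\sum_i d_iu_iH_i(u)\Big)\le C\int\big(|\nabla\zeta|^2+|\zeta\Delta\zeta|\big)\sum_i u_iu_{i^*}.
\]
In the localized Poho\v{z}aev identity the error has the same order as the energy. Here it has lower order, and Young's inequality absorbs it. For subcritical \eqref{laneEmden} this gives \eqref{CHL} directly, with $s=p+1$.
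\item[(d)] As we understand it, the energy estimate in \cite{OAI26} comes from a sign in a localized virial identity, proved through the Newtonian potential. Looking for such a sign was our starting point. We produce it by a different mechanism, the positivity of a mixed Monge-Amp\`ere expression in two convex envelopes. The idea that convex envelopes preserve supersolutions is due to Alvarez, Lasry and Lions \cite{ALL97}. Our operator $L$ is, in the variable $\sqrt t$, the limiting case of the Caffarelli-Silvestre extension operators \cite{CS07}, and \eqref{LiYau} is an estimate of Li-Yau type \cite{LY86}.
\end{enumerate}
\end{remark}

Neither exact coefficients nor scale invariance are needed for nonexistence.

\begin{theorem}\label{pinched}
Assume {\rm(C)} and {\rm(S)}. Let $K_1,\dots,K_N\ge1$ satisfy $\frac{\theta_i}{K_i}+\frac{\theta_{i^*}}{K_{i^*}}>\frac{n-2}{n}$ for all $i$. If $u\in C^2(\R^n;\R^N_+)$ and
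\[
H_i(u)\le-\Delta u_{i^*}\le K_iH_i(u)\quad\text{in }\R^n,\qquad i=1,\dots,N,
\]
then $u\equiv0$.
\end{theorem}

\begin{theorem}\label{general}
Assume {\rm(C)}. Let $d_1,\dots,d_N\in\R$ satisfy $d_i+d_{i^*}=n-2$, and put $P(u)=nH(u)-\sum_id_iu_iH_i(u)$. Suppose that $P>0$ on $\R^N_+\setminus\{0\}$, and that for some $\sigma_1,\sigma_2\in(\frac{n-2}{n},1)$ and $C>0$,
\[
\sum_iu_iu_{i^*}\le C\big(P(u)^{\sigma_1}+P(u)^{\sigma_2}\big)\qquad\text{on }\R^N_+.
\]
Then $u\equiv0$ is the only nonnegative solution of \eqref{system}.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(a)] The system $-\Delta u=c_1(x)v^p$, $-\Delta v=c_2(x)u^q$, with $pq>1$ and coefficients between positive constants, is discussed in \cite{CHL14} under a radial monotonicity assumption on $c_1,c_2$. By Theorem \ref{pinched} it has no positive solution as soon as
\[
\frac{\inf c_1}{\sup c_1}\cdot\frac1{p+1}+\frac{\inf c_2}{\sup c_2}\cdot\frac1{q+1}>\frac{n-2}{n}.
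\]
No monotonicity or modulus of continuity is required. Some restriction is necessary: if $\max\{\alpha,\beta\}<n-2$, the pair $(1+|x|^2)^{-\alpha/2}$, $(1+|x|^2)^{-\beta/2}$ solves a system of this form, cf. Lei and Li \cite{LL16}.
\item[(b)] Theorem \ref{general} allows critical terms. Let $p_0,q_0>0$ give equality in \eqref{subcritical}. Let $H$ be a sum of terms $c\,u^av^b$ as described after (C), with $\frac a{q_0+1}+\frac b{p_0+1}\le1$. Suppose it contains multiples of $u^{q+1}$ and $v^{p+1}$, where $q<q_0$, $p<p_0$ and $pq>1$. For $d_1=\frac n{q_0+1}$ and $d_2=\frac n{p_0+1}$ we get $P\ge c(u^{q+1}+v^{p+1})$, so the theorem applies to \eqref{hamiltonian}.
\end{enumerate}
\end{remark}

We do not treat unbounded weights or operators of other orders, and we leave two questions unanswered.

\noindent\textbf{Open problem 1.} Under (C) and (S) with $\sigma=\frac{n-2}n$, is each component of a nonnegative solution radial about some point?

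\noindent\textbf{Open problem 2.} Can geometric convexity be removed from (C)?

Section 2 constructs the envelope of a superharmonic function and proves an estimate for pairs of envelopes. Section 3 derives the local Poho\v{z}aev inequality, and then treats the subcritical case and the remaining case in turn.

\section{Preliminaries}

We work with functions $U(x,t)$ on $\R^n\times(0,\infty)$. The symbols $\nabla$, $\nabla^2$, $\dv$ and $\Delta$ act on $x$ only, and $DU=(\nabla U,U_t)$. We set
\[
LU=\Delta U+4tU_{tt},\qquad
A[U]=\begin{pmatrix}\nabla^2U-2U_tI&\nabla U_t\\ (\nabla U_t)^T&U_{tt}\end{pmatrix}.
\]
Rows and columns of such matrices are labelled $1,\dots,n,0$, with $0$ standing for $t$. For two symmetric matrices let
\[
Q(A,B)=\sum_{j=1}^n\big(A_{jj}B_{00}+B_{jj}A_{00}-2A_{j0}B_{j0}\big).
\]
For $I\subset\{1,\dots,N\}$ let $F_I=\{u\in\R^N_+:u_j=0\text{ for }j\notin I\}$, and let $F_I^\circ$ be the part of $F_I$ where $u_j>0$ for all $j\in I$.

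\subsection{Basic Inequalities}

\begin{lemma}\label{faces}
Assume {\rm(C)}. On $F_I^\circ$, either $H_i\equiv0$, or $H_i>0$ and $\log H_i$ is a convex function of $(\log u_j)_{j\in I}$. In both cases $H_i$ is locally Lipschitz on $F_I^\circ$.
\end{lemma}

\begin{proof}
Suppose $H_i(y)=0$ for some $y\in F_I^\circ$. Every point of $F_I^\circ$ is the geometric mean of $y$ and another point of $F_I^\circ$, so $H_i\equiv0$ there. Otherwise $\log H_i$ is continuous and midpoint convex in the logarithmic variables, hence convex and locally Lipschitz.
\end{proof}

\begin{lemma}\label{matrix}
If $A,B\ge0$, then $Q(A,B)\ge0$. If moreover $A\ge w\otimes w$, then
\[
\sum_{j=1}^n(w_jB_{00}-w_0B_{j0})^2\le B_{00}\,Q(A,B).
\]
\end{lemma}

\begin{proof}
The first claim follows from
\[
2|A_{j0}B_{j0}|\le2\sqrt{A_{jj}A_{00}B_{jj}B_{00}}\le A_{jj}B_{00}+B_{jj}A_{00}.
\]
By bilinearity it gives $Q(A,B)\ge Q(w\otimes w,B)$. Finally,
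\[
B_{00}\,Q(w\otimes w,B)=\sum_j\Big[(w_jB_{00}-w_0B_{j0})^2+w_0^2\big(B_{jj}B_{00}-B_{j0}^2\big)\Big],
\]
and $B_{jj}B_{00}\ge B_{j0}^2$.
\end{proof}

\subsection{The Envelope and a Comparison Principle}

For $x\in\R^n$ and $t\ge0$, let $\mathcal P(x,t)$ be the set of Borel probability measures $\mu$ on $\R^n$ with
\[
\int y\,d\mu(y)=x,\qquad\int|y-x|^2\,d\mu(y)\le t.
\]
Let $u\in C^2(\R^n)$ be nonnegative and superharmonic. If $u$ is not constant, then $u>0$, and we define its \emph{envelope} $U$ by
\begin{align}\label{envelope}
\log U(x,t)=\inf_{\mu\in\mathcal P(x,t)}\int\log u\,d\mu.
\end{align}
If $u$ is constant, we put $U\equiv u$.

For orientation, take $u(x)=\phi(|x-x_0|^2)$ with $\log\phi$ convex and decreasing. Then $U=\phi(|x-x_0|^2+t)$, and $LU$ is the value of $\Delta u$ at distance $(|x-x_0|^2+t)^{1/2}$ from $x_0$. So $t$ serves as a radial variable which needs no choice of centre.

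\begin{lemma}\label{regularity}
The envelope belongs to $C^{1,1}_{loc}(\R^n\times(0,\infty))$ and satisfies
\begin{align}\label{bounds}
0\le U\le u,\qquad 0\le-tU_t\le\frac n2\,u,\qquad\sqrt t\,|\nabla U|\le nu.
\end{align}
As $t\to0$, locally uniformly in $x$, we have $U\to u$, $\nabla U\to\nabla u$ and $U_t=O(1)$. If $u$ is not constant and $t>0$, the infimum in \eqref{envelope} is attained, and every minimizer has compact support.
\end{lemma}

\begin{proof}
We may assume that $u$ is not constant. Write $h=\log u$ and $\ell=\log U$.

\textbf{Step 1: minimizers and convexity.} Comparison with the fundamental solution gives $u(y)\ge c(1+|y|)^{2-n}$, so $h\ge-C\log(2+|y|)$. Measures in $\mathcal P(x,t)$ have bounded second moments. Hence they are tight, and $|y|$ and the negative part of $h$ are uniformly integrable. It follows that $\mathcal P(x,t)$ is weakly compact and that $\int h\,d\mu$ is lower semicontinuous on it. So the infimum is finite and attained.

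Clearly $\ell(x,0)=h(x)$, and $\ell$ is nonincreasing in $t$. With $r=t+|x|^2$ the constraints read $\int y\,d\mu=x$ and $\int|y|^2d\mu\le r$. Therefore $\ell$ is a convex function of $(x,r)$ on the convex set $\{r\ge|x|^2\}$.

\textbf{Step 2: contact points.} Fix $(x,t)$ with $t>0$ and a minimizer $\mu$. A supporting affine function in the variables $(x,r)$ provides $\omega\in\R^n$ and $s\ge0$ such that
\begin{align}\label{support}
\ell(x',t')\ge\ell(x,t)+\omega\cdot(x'-x)-s\big(t'-t+|x'-x|^2\big)\qquad\text{for } x'\in\R^n,\ t'\ge0.
\end{align}
Taking $t'=0$ we find
\begin{align}\label{phi}
\varphi(y):=h(y)-\ell(x,t)-\omega\cdot(y-x)+s\big(|y-x|^2-t\big)\ge0.
\end{align}
Since $\int\varphi\,d\mu=s\big(\int|y-x|^2d\mu-t\big)\le0$, the function $\varphi$ vanishes on $\supp\mu$. There it has a minimum, so
\begin{align}\label{contact}
\nabla h(y)=\omega-2s(y-x),\qquad\Delta h(y)\ge-2ns\qquad\text{for } y\in\supp\mu.
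\end{align}
Superharmonicity of $u$ means $\Delta h+|\nabla h|^2\le0$. Thus $|\omega-2s(y-x)|^2\le2ns$ on $\supp\mu$.

If $s=0$, this gives $\omega=0$. Then \eqref{phi} shows that $u$ attains its infimum, against the strong minimum principle. So $s>0$, and consequently $\int|y-x|^2d\mu=t$. Integrating $|\nabla h|^2\le2ns$ we obtain
\begin{align}\label{LiYau}
\int|\nabla h|^2d\mu=|\omega|^2+4ts^2\le2ns.
\end{align}
In particular
\begin{align}\label{size}
s\le\frac n{2t},\qquad|\omega|\le\frac n{\sqrt t},\qquad|y-x|\le\sqrt{\frac{2n}s}\quad\text{on }\supp\mu.
\end{align}

\textbf{Step 3: regularity.} As $s>0$ at every point, $\ell$ is strictly decreasing in $t$. For $0<t\le T$, convexity in $t$ gives $s\ge\ell(x,T)-\ell(x,T+1)$, which is a positive continuous function of $x$. By \eqref{size}, the supports of the minimizers stay in a fixed ball when $(x,t)$ stays in a bounded set. Next, by the definition of $\ell$,
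\[
\ell(x',t')\le\int h\big(x'+\sqrt{t'/t}\,(y-x)\big)\,d\mu(y),
\]
with equality at $(x',t')=(x,t)$. So on each compact subset of $\{t>0\}$, the function $\ell$ is the infimum of a family which is bounded in $C^2$. Hence $\ell$ is locally semiconcave. It is also convex in $(x,r)$, and so it is of class $C^{1,1}_{loc}$. Now \eqref{support} shows that $\omega=\nabla\ell$ and $s=-\ell_t$, and \eqref{bounds} follows from \eqref{size}.

\textbf{Step 4: the limit $t\to0$.} By \eqref{contact},
\[
\omega=\int\nabla h\,d\mu,\qquad 2st=-\int\big(\nabla h(y)-\nabla h(x)\big)\cdot(y-x)\,d\mu(y).
\]
Also $\ell=\int h\,d\mu$. For bounded $x$ and $t\le1$, the supports lie in a fixed ball, where $\nabla^2h$ is bounded. Hence $s\le C$, $|\omega-\nabla h(x)|\le C\sqrt t$ and $|\ell-h(x)|\le Ct$.
\end{proof}

The next lemma says that the envelope is convex and a supersolution at the same time.

\begin{lemma}\label{second}
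Let $u$ be nonconstant. At almost every $(x,t)$, with $\mu$ a minimizer in \eqref{envelope},
\begin{align}\label{secondOrder}
A[U]\ge\frac{DU\otimes DU}{U},\qquad -LU\ge U\int\frac{-\Delta u}{u}\,d\mu\ge0.
\end{align}
\end{lemma}

\begin{proof}
Consider a point where $\ell$ is twice differentiable. After a translation it is $(0,t)$. We keep the notation of the previous proof. Let $\Phi$ be the difference of the two sides of \eqref{support}, regarded as a function of $(x',r')$, where $r'=t'+|x'|^2$. It is convex and nonnegative, it vanishes at $\xi=(0,t)$, and $\Phi(y,|y|^2)=\varphi(y)$. By the chain rule its Hessian at $\xi$ is $M=A[\ell]$. Thus $M\ge0$. Since $A[U]=U(M+D\ell\otimes D\ell)$, the first inequality follows.

Let $E=\operatorname{diag}(1,\dots,1,4t)$, so that
\begin{align}\label{trace}
L\ell=\operatorname{tr}(EM)-2ns.
\end{align}
Diagonalizing $E^{1/2}ME^{1/2}$, we write $M=\sum_k\kappa_k\,\nu_k\otimes\nu_k$, with $\kappa_k>0$ and $\nu_k=(e_k,c_k)\in\R^n\times\R$ such that
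\[
\nu_j\cdot E\nu_k=e_j\cdot e_k+4tc_jc_k=\delta_{jk}.
\]
Then $\operatorname{tr}(EM)=\sum_k\kappa_k$.

If $y\in\supp\mu$, then $\Phi$ vanishes on the segment from $\xi$ to $(y,|y|^2)$. So $M$ annihilates $(y,|y|^2-t)$, that is,
\[
e_k\cdot y+c_k(|y|^2-t)=0\qquad\text{for all }k.
\]
It follows that the vectors $X_k(y)=e_k+2c_ky$ are orthonormal for every $y\in\supp\mu$:
\[
X_j\cdot X_k=e_j\cdot e_k+2c_k\,e_j\cdot y+2c_j\,e_k\cdot y+4c_jc_k|y|^2=e_j\cdot e_k+4tc_jc_k=\delta_{jk}.
\]

Fix $k$ and move each point $y$ to $y_\varepsilon=y+\varepsilon X_k(y)$. Since $\int y\,d\mu=0$ and $\int|y|^2d\mu=t$,
\[
\int(y_\varepsilon,|y_\varepsilon|^2)\,d\mu=\xi+\varepsilon E\nu_k+O(\varepsilon^2).
\]
Jensen's inequality gives
\[
\Phi\big(\xi+\varepsilon E\nu_k+O(\varepsilon^2)\big)\le\int\varphi(y_\varepsilon)\,d\mu.
\]
The left side is $\frac12\varepsilon^2\kappa_k+o(\varepsilon^2)$. On the compact set $\supp\mu$ we have $\varphi=0$, $\nabla\varphi=0$ and $\nabla^2\varphi\ge0$. Letting $\varepsilon\to0$ we get $\kappa_k\le\int X_k\cdot(\nabla^2\varphi)X_k\,d\mu$. By orthonormality,
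\[
\sum_k\kappa_k\le\int\Delta\varphi\,d\mu=\int\Delta h\,d\mu+2ns.
\]
Together with \eqref{trace} and the equality in \eqref{LiYau}, this yields
\[
\frac{LU}U=L\ell+|\omega|^2+4ts^2\le\int\big(\Delta h+|\nabla h|^2\big)\,d\mu=\int\frac{\Delta u}u\,d\mu.\qedhere
\]
\end{proof}

We note two consequences, which are trivial for constant $u$. First, $U_{tt}\ge0$, and integration by parts with Lemma \ref{regularity} gives
\begin{align}\label{moment}
\int_0^\infty tU_{tt}\,dt\le u(x)\qquad\text{for a.e. }x.
\end{align}
Second, $LU-2nU_t=\sum_{j=1}^nA[U]_{jj}+4tA[U]_{00}\ge0$. Hence, by \eqref{bounds},
\begin{align}\label{upper}
0\le-LU\le\frac{n^2u}t\qquad\text{a.e.}
\end{align}

\begin{lemma}[Comparison Principle]\label{comparison}
Assume {\rm(C)}. Let $u\in C^2(\R^n;\R^N_+)$ satisfy $-\Delta u_{i^*}\ge H_i(u)$ for all $i$, and let $U=(U_1,\dots,U_N)$ consist of the envelopes of its components. Then
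\[
-LU_{i^*}\ge H_i(U)\quad\text{a.e.},\qquad\lim_{t\to\infty}H(U(x,t))=0\quad\text{for every }x.
\]
\end{lemma}

\begin{proof}
Each component is either positive or identically zero. So $u$ and $U$ take values in a single set $F_I^\circ$. If $H_i\equiv0$ there, the first claim follows from \eqref{upper}.

Otherwise $H_i>0$ on $F_I^\circ$ by Lemma \ref{faces}, and $u_{i^*}$ is not constant. Let $\mu$ be a minimizer for $u_{i^*}$ at a point $(x,t)$ where \eqref{secondOrder} holds. Put $\bar u_j=\exp\int\log u_j\,d\mu$ for $j\in I$, and $\bar u_j=0$ for $j\notin I$. Since $\mu$ is admissible in \eqref{envelope} for every component, we have $\bar u_j\ge U_j$ for all $j$, and $\bar u_{i^*}=U_{i^*}$. We now use Lemma \ref{second}, Jensen's inequality twice, and the monotonicity of $H_i$:
\[
-LU_{i^*}\ge U_{i^*}\int\frac{H_i(u)}{u_{i^*}}\,d\mu\ge\exp\int\log H_i(u)\,d\mu\ge H_i(\bar u)\ge H_i(U).
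\]
This proves the first claim.

By \eqref{upper} and continuity, $H_i(U)\le n^2u_{i^*}/t$ everywhere. Since $H(0)=0$ and the $H_i$ are nondecreasing,
\[
0\le H(U)\le\sum_iU_iH_i(U)\le\frac{n^2}t\sum_iu_iu_{i^*}.\qedhere
\]
\end{proof}

\subsection{Poho\v{z}aev Identity and the Key Estimate}

Let $a+b=n-2$. For $U,V\in C^{1,1}_{loc}(\R^n\times(0,\infty))$ we define
\begin{align*}
\mathcal R&=V_t\,LU+U_t\,LV, & \mathcal Q&=Q(A[U],A[V]),\\
J_1&=V_{tt}\nabla U-U_t\nabla V_t, & J_2&=U_{tt}\nabla V-V_t\nabla U_t,\\
\psi&=\nabla U\cdot\nabla V, & G&=V_t\nabla U+U_t\nabla V,\\
W&=aU\nabla V+bV\nabla U, & Y&=aUV_{tt}+bVU_{tt}-nU_tV_t.
\end{align*}

\begin{lemma}\label{identity}
In the sense of distributions on $\R^n\times(0,\infty)$,
\begin{align}\label{pohozaev}
n\mathcal R+2t\mathcal Q=-n\psi_t-2t\psi_{tt}-t\dv W_{tt}+n\dv(tG)_t-2t\dv(aJ_1+bJ_2)+t\Delta Y.
\end{align}
\end{lemma}

\begin{proof}
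Both sides are continuous under convergence of $U,V$ in $W^{2,2}_{loc}$, so we may assume that $U,V$ are smooth. Put $Z=U_tV_t$ and $J=J_1+J_2$. Then $J+\nabla Z=V_{tt}\nabla U+U_{tt}\nabla V$, and
\[
\mathcal Q=(\Delta U-2nU_t)V_{tt}+(\Delta V-2nV_t)U_{tt}-2\nabla U_t\cdot\nabla V_t.
\]
The product rule gives
\begin{align*}
\mathcal R&=\dv G-\psi_t+4tZ_t, & \mathcal Q&=\dv(J+\nabla Z)-\psi_{tt}-2nZ_t,\\
G&=(tG)_t-t(J+2\nabla Z), & (U\nabla V)_{tt}&=J_2-J_1+\nabla(UV_{tt}+Z).
\end{align*}
The terms in $Z_t$ cancel in $n\mathcal R+2t\mathcal Q$, and the first three formulas give
\[
n\mathcal R+2t\mathcal Q=-n\psi_t-2t\psi_{tt}+n\dv(tG)_t-t\dv\big((n-2)J+2(n-1)\nabla Z\big).
\]
The fourth formula, and the same formula with $U$ and $V$ exchanged, give
\[
W_{tt}=(a-b)(J_2-J_1)+\nabla\big(Y+2(n-1)Z\big).
\]
Hence $(n-2)J+2(n-1)\nabla Z=W_{tt}+2(aJ_1+bJ_2)-\nabla Y$, and \eqref{pohozaev} follows.
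\end{proof}

The following estimate involves no equation.

\begin{proposition}\label{key}
Let $u,v\in C^2(\R^n)$ be nonnegative and superharmonic, with envelopes $U,V$, and let $a+b=n-2$. Then $\mathcal R\ge0$ a.e., and for all $\zeta\in C_c^\infty(\R^n)$,
\[
n\int_0^\infty\!\!\int\zeta^2\mathcal R\,dx\,dt\le-\int\zeta^2\big(au\Delta v+bv\Delta u\big)\,dx+C\int\big(|\nabla\zeta|^2+|\zeta\Delta\zeta|\big)uv\,dx,
\]
where $C$ depends only on $n$ and $a$.
\end{proposition}

\begin{proof}
The functions $U_t,V_t,LU,LV$ are nonpositive, so $\mathcal R\ge0$. Lemma \ref{second} and Lemma \ref{matrix}, with $w=DU/\sqrt U$ and then with $U$ and $V$ exchanged, give
\begin{align}\label{J}
\mathcal Q\ge0,\qquad|J_1|^2\le UV_{tt}\,\mathcal Q,\qquad|J_2|^2\le VU_{tt}\,\mathcal Q.
\end{align}
If $u$ or $v$ is constant, then $\mathcal Q$, $J_1$ and $J_2$ vanish, and \eqref{J} still holds.

Choose a smooth nondecreasing $\vartheta_0$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For small $\varepsilon>0$ put $\vartheta(t)=\vartheta_0(t/\varepsilon)\big(1-\vartheta_0(\varepsilon t)\big)$, and let $\eta=\zeta^2$. Testing \eqref{pohozaev} with $\eta(x)\vartheta(t)$ gives
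\begin{align}\label{tested}
\iint\eta\vartheta\,(n\mathcal R+2t\mathcal Q)=I_1+I_2,
\end{align}
where
\begin{align*}
I_1&=\iint\Big[\big(n\vartheta'-2(t\vartheta)''\big)\eta\psi+(t\vartheta)''\,\nabla\eta\cdot W+n\vartheta'\,\nabla\eta\cdot tG\Big],\\
I_2&=\iint t\vartheta\,\big[2\nabla\eta\cdot(aJ_1+bJ_2)+Y\Delta\eta\big].
\end{align*}

\textbf{Limit of $I_1$.} The functions $\vartheta'$ and $(t\vartheta)''$ are supported in $[\varepsilon,2\varepsilon]\cup[1/\varepsilon,2/\varepsilon]$, and are bounded in $L^1$ independently of $\varepsilon$. Each has integral $1$ over $[\varepsilon,2\varepsilon]$. By Lemma \ref{regularity}, locally uniformly in $x$, the quantities $\psi$, $W$ and $tG$ tend to $0$ as $t\to\infty$. As $t\to0$ they tend to $\nabla u\cdot\nabla v$, $au\nabla v+bv\nabla u$ and $0$, respectively. Therefore
\[
\lim_{\varepsilon\to0}I_1=(n-2)\int\eta\,\nabla u\cdot\nabla v+\int\nabla\eta\cdot(au\nabla v+bv\nabla u)=-\int\eta\,(au\Delta v+bv\Delta u).
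\]

\textbf{Estimate for $I_2$.} By \eqref{J} and Young's inequality,
\[
\big|2\nabla\eta\cdot(aJ_1+bJ_2)\big|\le2\eta\mathcal Q+4|\nabla\zeta|^2\big(a^2UV_{tt}+b^2VU_{tt}\big).
\]
By \eqref{bounds} and \eqref{moment}, for a.e. $x$,
\[
\int_0^\infty t\,(UV_{tt}+VU_{tt})\,dt\le2uv,\qquad\int_0^\infty t\,U_tV_t\,dt\le\frac n2\,u\int_0^\infty|V_t|\,dt\le\frac n2\,uv.
\]
Consequently
\[
I_2\le\iint2t\eta\vartheta\,\mathcal Q+C\int\big(|\nabla\zeta|^2+|\zeta\Delta\zeta|\big)uv.
\]
The integral containing $\mathcal Q$ is finite, because $\eta\vartheta$ has compact support in $\{t>0\}$. It cancels the same term on the left of \eqref{tested}. We conclude by Fatou's lemma as $\varepsilon\to0$.
\end{proof}

\section{Proof of the Liouville Theorems}

All the nonexistence statements follow from one inequality, which holds for supersolutions and needs no condition on the exponents.

\begin{theorem}\label{local}
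Assume {\rm(C)}, and let $d_1,\dots,d_N\in\R$ satisfy $d_i+d_{i^*}=n-2$. Let $u\in C^2(\R^n;\R^N_+)$ satisfy $-\Delta u_{i^*}\ge H_i(u)$ for all $i$. Put
\[
\Pi=nH(u)+\sum_id_iu_i\Delta u_{i^*},\qquad S=\sum_iu_iu_{i^*}.
\]
Then for all $\zeta\in C_c^\infty(\R^n)$,
\begin{align}\label{localIneq}
\int\zeta^2\,\Pi\le C\int\big(|\nabla\zeta|^2+|\zeta\Delta\zeta|\big)S,
\end{align}
where $C$ depends only on $n$ and the $d_i$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{key} to the pair $(u_i,u_{i^*})$ with $(a,b)=(d_i,d_{i^*})$, sum over $i$, and divide by $2$. This gives
\[
n\int_0^\infty\!\!\int\zeta^2\sum_i\partial_tU_i\,LU_{i^*}\,dx\,dt\le-\int\zeta^2\sum_id_iu_i\Delta u_{i^*}+C\int\big(|\nabla\zeta|^2+|\zeta\Delta\zeta|\big)S.
\]
Since $\partial_tU_i\le0$, Lemma \ref{comparison} shows that
\[
\sum_i\partial_tU_i\,LU_{i^*}\ge-\sum_iH_i(U)\,\partial_tU_i=-\partial_tH(U)\qquad\text{a.e.}
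\]
By Lemmas \ref{regularity} and \ref{comparison}, the integral of the right side over $t\in(0,\infty)$ equals $H(u(x))$.
\end{proof}

Under (S) we shall also use
\begin{align}\label{euler}
\sum_i\theta_iu_iH_i(u)=H(u),\qquad\sum_iu_iu_{i^*}\le CH(u)^\sigma.
\end{align}
The first relation is Euler's identity. For the second, homogeneity and positivity give $H(u)\ge c\sum_iu_i^{1/\theta_i}$, and $\theta_i+\theta_{i^*}=\sigma$.

\subsection{Case 1: Subcritical systems}

In the setting of Theorem \ref{local}, suppose that
\begin{align}\label{coercive}
\Pi\ge0,\qquad S\le C\big(\Pi^{\sigma_1}+\Pi^{\sigma_2}\big)\quad\text{in }\R^n,\qquad\sigma_1,\sigma_2\in\Big(\frac{n-2}n,1\Big).
\end{align}
We claim that $\Pi\equiv0$.

Take $\chi\in C_c^\infty(B_{2R})$ with $0\le\chi\le1$, $\chi=1$ on $B_R$, and $|\nabla\chi|^2+|\Delta\chi|\le CR^{-2}$. Take an integer $m\ge\max_j(1-\sigma_j)^{-1}$, so that $\chi^{2m-2}\le\chi^{2m\sigma_j}$. With $\zeta=\chi^m$, inequality \eqref{localIneq} and Young's inequality give
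\[
\int\chi^{2m}\Pi\le\frac C{R^2}\sum_{j=1}^2\int_{B_{2R}}\big(\chi^{2m}\Pi\big)^{\sigma_j}\le\frac12\int\chi^{2m}\Pi+C\sum_{j=1}^2R^{\,n-\frac2{1-\sigma_j}}.
\]
We arrive at the energy estimate
\begin{align}\label{energy}
\int_{B_R}\Pi\le C\sum_{j=1}^2R^{\,n-\frac2{1-\sigma_j}}.
\end{align}
Both exponents are negative, because $\sigma_j>\frac{n-2}n$. Letting $R\to\infty$ proves the claim.

\begin{proof}[Proof of Theorem \ref{general}]
For a solution of \eqref{system} we have $\Pi=P(u)$, and \eqref{coercive} holds by assumption. So $P(u)\equiv0$, and $u\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pinched}]
Put
\[
d_i=(n-2)\,\frac{\theta_i/K_i}{\theta_i/K_i+\theta_{i^*}/K_{i^*}}.
\]
Then $d_i>0$, $d_i+d_{i^*}=n-2$ and $d_iK_i<n\theta_i$. By \eqref{euler},
\[
\Pi\ge\sum_i(n\theta_i-d_iK_i)\,u_iH_i(u)\ge\delta H(u)
\]
for some $\delta>0$, and so $S\le C\Pi^\sigma$. The assumption on the $K_i$ implies $\sigma>\frac{n-2}n$. Thus \eqref{coercive} holds with $\sigma_1=\sigma_2=\sigma$. Hence $H(u)\equiv0$, and $u\equiv0$.
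\end{proof}

The choice $K_i=1$ gives the first assertion of Theorem \ref{main}. For \eqref{laneEmden} one has $\frac2{1-\sigma}=(p+1)\beta$, so \eqref{energy} contains \eqref{CHL} with $s=p+1$.

\subsection{Case 2: Critical and supercritical systems}

Assume (C), (S) and $\sigma\le\frac{n-2}n$. We follow the shooting method of \cite{LGZ06,Li13}. Write $f_i=H_{i^*}$, so that \eqref{system} reads $-\Delta u_i=f_i(u)$.

Choose a minimal nonempty set $I\subset\{1,\dots,N\}$ such that $f_j=0$ on $F_I$ for all $j\notin I$. Such a set exists, since the full index set has this property. Let $\Sigma$ be the simplex $\{\xi\in F_I:\sum_i\xi_i=1\}$, and let $\partial\Sigma=\Sigma\setminus F_I^\circ$. By minimality and Lemma \ref{faces},
\begin{align}\label{irreducible}
\text{for each }\xi\in\partial\Sigma\text{ there is }j\in I\text{ with }\xi_j=0\text{ and }f_j(\xi)>0.
\end{align}
For $\xi\in\Sigma\setminus\partial\Sigma$, consider the radial problem
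\[
r^{n-1}u_i'(r)=-\int_0^r\rho^{n-1}f_i(u)\,d\rho,\qquad u(0)=\xi.
\]
By Lemma \ref{faces} it has a unique solution with values in $F_I^\circ$ on a maximal interval $[0,r_\xi)$, and the solution depends continuously on $\xi$. The functions $u_i$ and $r^{n-1}u_i'$ are nonincreasing, and $|u'|\le Cr$ with $C$ independent of $\xi$. It suffices to show that $r_\xi=\infty$ for some $\xi$.

Suppose not. Then each solution extends in $C^1$ to $r_\xi$, and $T(\xi):=u(r_\xi)\in F_I\setminus F_I^\circ$. Put $T(\xi)=\xi$ on $\partial\Sigma$. We check that $T$ is continuous on $\Sigma$.

Let $\xi\notin\partial\Sigma$, and choose $j\in I$ with $u_j(r_\xi)=0$. Then $u_j'(r_\xi)<0$. For small $\delta>0$ and $\xi'$ close enough to $\xi$, the solution starting at $\xi'$ exists up to $r_\xi-\delta$. There it satisfies $u_j\le C\delta$ and $u_j'\le-c$, with $C,c>0$ independent of $\delta$. The monotonicity of $r^{n-1}u_j'$ gives $r_{\xi'}\le r_\xi+C\delta$. Hence $|T(\xi')-T(\xi)|\le C\delta$.

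Let $\xi\in\partial\Sigma$, and take $j$ from \eqref{irreducible}. For $\xi'\notin\partial\Sigma$ near $\xi$ and for small $r$ we have $f_j(u)\ge c>0$, so $u_j(r)\le\xi_j'-cr^2/(2n)$. Hence $r_{\xi'}\to0$ and $T(\xi')\to\xi$ as $\xi'\to\xi$.

If $T$ never vanished, then $T/\sum_iT_i$ would be a retraction of $\Sigma$ onto $\partial\Sigma$, which is impossible. So $u(r_\xi)=0$ for some $\xi\notin\partial\Sigma$. Let $d_i=(n-2)\theta_i/\sigma$. Differentiating and using \eqref{euler}, we obtain the radial Poho\v{z}aev identity
\[
\frac d{dr}\Big[r^n\Big(\frac12\sum_iu_i'u_{i^*}'+H(u)\Big)+r^{n-1}\sum_id_iu_iu_{i^*}'\Big]=\Big(n-\frac{n-2}\sigma\Big)r^{n-1}H(u)\le0.
\]
Integration over $(0,r_\xi)$ gives $\sum_iu_i'(r_\xi)u_{i^*}'(r_\xi)\le0$.

Every term of this sum is nonnegative. By \eqref{euler} there is an $i$ with $\xi_iH_i(\xi)>0$. From $\xi_i>0=u_i(r_\xi)$ we get $u_i'(r_\xi)<0$. From $f_{i^*}(\xi)=H_i(\xi)>0$ we get $u_{i^*}'(r_\xi)<0$. So the sum is positive, a contradiction. This completes the proof of Theorem \ref{main}. \hfill$\Box$

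\end{document}
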